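# Optimal tensor-train ranks of gapped ground states via proxy points

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state of a gapped chain of $n$ quantum spins has tensor-train (matrix product) approximations of small rank. How small the rank can be made has remained open. For accuracy $\tau$, the bound of Arad, Kitaev, Landau, and Vazirani is $\exp(\tilde O(\log^{3/4}(n/\tau)))$, while solvable models suggest the exponent $1/2$. We show that the correct exponent is $2/3$. We first extend the proxy point approximation of the Cauchy kernel to matrix arguments. This removes the energy truncation in earlier proofs and gives the exponent $2/3$ up to a logarithmic factor, even for projectors onto degenerate ground spaces. An algebraic recompression then removes that factor for unique ground states. Finally, we construct a gapped chain that attains the bound. For gap $\Delta$, local dimension at least eight, and large $n/\tau$, the logarithm of the worst-case rank thus has exact order $\min\{n,\Delta^{-1/3}\log^{2/3}(n/\tau)\}$.

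## 1. Introduction

We study the compression of the lowest eigenvector of a Hermitian matrix
$$H=\sum_{x=1}^{n-1}h_x\quad\text{on }(\mathbb C^d)^{\otimes n},\qquad \|h_x\|\le1, \tag{1.1}$$
where $h_x$ is Hermitian and acts only on the sites $x$ and $x+1$. Let $E_0$ be the smallest eigenvalue and $P$ its spectral projector. We assume that $H$ is *gapped*: all other eigenvalues are at least $E_0+\Delta$, where $0<\Delta\le1$. If $E_0$ is simple, its unit eigenvector $\Omega$ is the *ground state*.

Cutting the chain after site $x$ turns a vector into a $d^x\times d^{n-x}$ matrix. The largest rank of these matrices is the *tensor-train rank*, or bond dimension, of the vector. It governs the cost of the density matrix renormalization group and related eigensolvers. Let $\chi(n,\tau,\Delta)$ be the smallest integer such that every ground state as above is within distance $\tau$ of a vector of tensor-train rank at most $\chi$. The problem is to determine $\chi$.

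The area law of Hastings [7] gives a bound polynomial in $n/\tau$ for fixed $\Delta$. Arad, Kitaev, Landau, and Vazirani [1] improved this, for large $L=\log(n/\tau)$, to
$$\log\chi=\tilde O\big(\Delta^{-1/4}L^{3/4}\big), \tag{1.2}$$
where $\tilde O$ hides logarithmic factors. Later work covers degenerate ground states and algorithms [3, 8], long-range interactions [9, 10], and two dimensions [13]. To our knowledge, (1.2) is still the best bound for (1.1).

In solvable gapped chains, on the other hand, the $j$th singular value at a cut behaves like $\exp(-c\log^2j)$. Okunishi, Hieida, and Akutsu [12] proposed that this law is universal for noncritical systems. It corresponds to $\log\chi\sim L^{1/2}$.

The exponent $3/4$ has a specific source. The proof in [1] keeps $q$ bonds near the cut and approximates $P$ by a Chebyshev polynomial in $H$. To bound the norm, it truncates the energy of the rest of the chain at a height of order $L$. The degree is then about $L\sqrt{(q+L)/\Delta}$, and the logarithm of the rank is about $q+\text{degree}/q$. A polynomial in the *resolvent* of $H$ needs no truncation, and its degree is only $L\sqrt{q/\Delta}$. The difficulty is that the resolvent has large rank even for two uncoupled half-chains.

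That resolvent is a Cauchy kernel with matrix arguments. Ye, Xia, and Ying [16] compress Cauchy kernels by integrating over a contour between two point sets and applying the trapezoidal rule. The nodes, called *proxy points*, depend only on the regions containing the sets. We use this idea with numerical ranges in place of the point sets.

Our results are as follows.

1. **Analytical compression (Theorem 3.2).** At any cut, $P$ has an approximation of accuracy $e^{-L}$ and Kronecker rank $\exp(\tilde O(\Delta^{-1/3}L^{2/3}))$, whatever the multiplicity of $E_0$. This already improves (1.2).
2. **Hybrid compression (Theorem 4.2).** For large $r$, the best rank-$r$ error of $\Omega$ at any cut is at most $\exp(-c\sqrt\Delta\log^{3/2}r)$.
3. **Optimality (Theorems 5.3 and 5.4).** An explicit chain attains this rate, so a gap alone does not imply the law $\exp(-c\log^2j)$. For $d\ge8$, $\Delta\le1/10$, $\tau\le1/2$, and $\log(n/\tau)\ge\Delta^{-1}\log^3(2/\Delta)$,
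$$\log\big(2\chi(n,\tau,\Delta)\big)\asymp\min\big\{n,\ \Delta^{-1/3}\log^{2/3}(n/\tau)\big\}. \tag{1.3}$$

Several ingredients come from earlier work. The Chebyshev filter, the choice of a rarely crossed bond, and the passage from projectors to vectors are from [1, 2]. Quadrature approximations to inverses of Kronecker sums are developed in [6]. Section 4 uses optimized nested weights; as we recall, a device of this kind occurs in [13], and we claim no priority for it. Section 5 uses color matching as in [11] and Gärtner's transform [5].

Section 2 derives the proxy point approximation, and Section 3 applies it to $P$. Section 4 gives the recompression, and Section 5 the lower bounds. We use the following notation.

- $C$ and $c$ are positive constants that depend only on $d$ and may change between occurrences. The constants in $\asymp$ also depend only on $d$. All norms are 2-norms, and $\mathbf i=\sqrt{-1}$.
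- For a vector $v$, $\operatorname{rank}_xv$ is its rank at the cut after site $x$. For a matrix $K$, $\operatorname{rank}_xK$ is the least number of terms in a representation $K=\sum_jA_j\otimes B_j$ across that cut.
- $\sigma_1\ge\sigma_2\ge\cdots$ are the singular values of $\Omega$ at cut $x$, and $\mathcal E_x(r)=(\sum_{j>r}\sigma_j^2)^{1/2}$ is its best rank-$r$ error there.

Moving a cut by one site multiplies the rank of a vector by at most $d$, and that of a matrix by at most $d^2$. Also, by expansion in matrix units, $h_x$ is a sum of $d^2$ Kronecker products whose factors have norm at most one.

## 2. The proxy point method for matrix arguments and its accuracy

### 2.1. Derivation by contour integration

Let $A$ and $B$ be square matrices with numerical ranges in
$$\Sigma=\{w\in\mathbb C:\ \operatorname{Re}w\ge1,\ |\operatorname{Im}w|\le\operatorname{Re}w\}.$$
The imaginary axis separates $\Sigma$ from $-\Sigma$ and serves as the proxy surface. We have
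$$(A\otimes I+I\otimes B)^{-1}=\frac1{2\pi}\int_{\mathbb R}(A-\mathbf iy)^{-1}\otimes(B+\mathbf iy)^{-1}\,dy. \tag{2.1}$$
To see this, multiply the integrand by $(A-\mathbf iy)\otimes I+I\otimes(B+\mathbf iy)$. The result is $I\otimes(B+\mathbf iy)^{-1}+(A-\mathbf iy)^{-1}\otimes I$. Both spectra lie in the right half-plane, so each term has principal value integral $\pi I$.

Substituting $y=\sinh t$ and applying the trapezoidal rule gives, for an integer $M\ge1$, the proxy points and weights
$$z_j=\mathbf i\sinh(j/M),\qquad \omega_j=\frac{\cosh(j/M)}{2\pi M},\qquad |j|\le M^2. \tag{2.2}$$

### 2.2. Error analysis

We use the following form of [15, Theorem 5.1]. Suppose $f$ is analytic in the strip $|\operatorname{Im}t|<b$ and tends to zero uniformly at infinity there. If $\int|f|\le I_0$ on each horizontal line in the strip, then the infinite trapezoidal sum with step $h$ differs from $\int_{\mathbb R}f$ by at most $2I_0/(e^{2\pi b/h}-1)$. Pairing with unit vectors extends this to matrices.

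**Lemma 2.1.** *If $A$ and $B$ have numerical ranges in $\Sigma$, then*
$$\Big\|(A\otimes I+I\otimes B)^{-1}-\sum_{|j|\le M^2}\omega_j(A-z_j)^{-1}\otimes(B+z_j)^{-1}\Big\|\le42e^{-M}.$$

*Proof.* Let $t=t_1+\mathbf it_2$ with $|t_2|\le1/4$, and let $z=\mathbf i\sinh t$. The function $\ell(w)=2\operatorname{Re}w-|\operatorname{Im}w|$ is $\sqrt5$-Lipschitz and is at least $1$ on $\Sigma$. Also,
$$\ell(\pm z)\le0.5\cosh t_1-0.96|\sinh t_1|\le1-0.46\cosh t_1.$$
Thus $\operatorname{dist}(\pm z,\Sigma)\ge(\cosh t_1)/5$. The norm of a resolvent is at most the reciprocal of the distance to the numerical range. The transformed integrand therefore satisfies
$$\Big\|\frac{\cosh t}{2\pi}(A-z)^{-1}\otimes(B+z)^{-1}\Big\|\le\frac4{\cosh t_1}.$$
With $b=1/4$, $I_0=4\pi$, and $h=1/M$, the quadrature error is at most $8\pi/(e^{\pi M/2}-1)\le26e^{-M}$. The terms with $|j|>M^2$ contribute at most $16e^{-M}$. ∎

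The proxy points do not depend on $A$ or $B$. In particular, they stay fixed when $A$ and $B$ vary with parameters, which is essential in the next section.

## 3. Low-rank approximation of the ground state projector

### 3.1. Compression of a rational filter

In this subsection, $E_0$ may have any multiplicity.

**Proposition 3.1.** *For every cut $x$ and all integers $p,q\ge1$, there is a matrix $K$ with*
$$\|K-P\|\le Ce^{-p\sqrt{q\Delta}/4},\qquad \operatorname{rank}_xK\le\exp\big(Cq+Cp\log(2pq)\big).$$

*Proof.* If $x+q>n$, then $\operatorname{rank}_xP\le d^{2q}$ and we take $K=P$. Otherwise, put $V_s=h_{x+s-1}$ for $1\le s\le q$. After a scalar shift,
$$H=H_-+H_++\sum_{s=1}^qV_s,$$
where $H_-$ acts on the sites $\le x$, $H_+$ acts on the sites $\ge x+q$, and both have smallest eigenvalue zero. Then $|E_0|\le q$.

*The filter.* Let $R=(H/q+16)^{-1}$. Its largest eigenvalue is $\rho_0=(E_0/q+16)^{-1}$. The others lie in $(0,\rho]$, where $\rho=((E_0+\Delta)/q+16)^{-1}$. Note that
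$$\rho_0\ge\tfrac1{17},\qquad\rho\ge\tfrac1{18},\qquad\rho_0/\rho\ge1+\tfrac{\Delta}{17q}.$$
Put $m=pq$, and use the Chebyshev polynomial $T_m$ to define
$$Q(t)=\frac t{\rho_0}\,\frac{T_m(t/\rho)}{T_m(\rho_0/\rho)}=\sum_{j=0}^mc_jt^{j+1}.$$
We have $T_m(1+u)\ge\frac12(1+\sqrt{2u})^m$ for $u\ge0$. By the three-term recurrence, the absolute values of the coefficients of $T_m$ sum to at most $3^m$. Hence
$$\|Q(R)-P\|\le2e^{-\frac m4\sqrt{\Delta/q}},\qquad\sum_j|c_j|\le\Gamma:=17\cdot54^m. \tag{3.1}$$

*Expansion in the bonds.* On the polydisk $|\zeta_0|,\dots,|\zeta_q|\le2$, let
$$G(\zeta)=\frac1q\Big(H_-+H_++\sum_{s=1}^q\zeta_sV_s\Big)+16-\zeta_0.$$
Its Hermitian part is at least $12I$, so $\|G(\zeta)^{-1}\|\le1/12$. Cauchy's estimates give
$$G(\zeta)^{-1}=\sum_\nu R_\nu\zeta^\nu,\qquad\|R_\nu\|\le2^{-|\nu|}.$$
Since $G(\zeta_0,1,\dots,1)^{-1}=\sum_j\zeta_0^jR^{j+1}$, we obtain, with $c_j=0$ for $j>m$,
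$$Q(R)=\sum_\nu c_{\nu_0}R_\nu. \tag{3.2}$$

Discard the indices with $\nu_s>8p$ for all $s=1,\dots,q$. This changes (3.2) by at most $\Gamma2^{-8m}$. The remaining indices are partitioned into the sets
$$\mathcal I_{s,i}=\{\nu:\ \nu_1,\dots,\nu_{s-1}>8p,\ \nu_s=i\},\qquad1\le s\le q,\quad0\le i\le8p.$$

*Proxy point approximation.* Fix $s$. When $\zeta_s=0$, we have $G=A\otimes I+I\otimes B$ across the cut $x+s-1$, where
$$A=\frac1q\Big(H_-+\sum_{1\le t<s}\zeta_tV_t\Big)+8-\zeta_0,\qquad B=\frac1q\Big(H_++\sum_{t>s}\zeta_tV_t\Big)+8.$$
Points of both numerical ranges have real part at least $4$ and imaginary part of modulus at most $4$. They therefore lie in $\Sigma$.

Let $S=(A\otimes I+I\otimes B)^{-1}$, and let $\tilde S$ be its approximation from Lemma 2.1 with $M=8m$. Both have norm at most $1/6$. The coefficient of $\zeta_s^i$ in $G^{-1}$ is $F_{s,i}=S(-V_sS/q)^i$. Put $\tilde F_{s,i}=\tilde S(-V_s\tilde S/q)^i$. By telescoping,
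$$\|F_{s,i}-\tilde F_{s,i}\|\le42(i+1)6^{-i}e^{-8m}\quad\text{on the polydisk}. \tag{3.3}$$

For $\nu\in\mathcal I_{s,i}$, replace $R_\nu$ in (3.2) by the corresponding Taylor coefficient of $\tilde F_{s,i}$. Call the resulting sum over $\mathcal I_{s,i}$ the matrix $K_{s,i}$, and let $K=\sum_{s,i}K_{s,i}$. Cauchy's estimates applied to (3.3) give
$$\|K-Q(R)\|\le\Gamma\big(2^{-8m}+61\,q\,2^{q-1}e^{-8m}\big)\le Ce^{-m},$$
where we used $q2^{q-1}\le4^m$. Together with (3.1), this proves the error bound.

*The rank.* The matrix $\tilde F_{s,i}$ is a sum of at most $(2M^2+1)^{i+1}d^{2i}$ terms of the form
$$A'(\zeta_0,\dots,\zeta_{s-1})\otimes B'(\zeta_{s+1},\dots,\zeta_q).$$
The factors are holomorphic near the polydisk, so their Taylor coefficients are absolutely summable. The set $\mathcal I_{s,i}$ is a Cartesian product, and the weight $c_{\nu_0}$ involves only the first group of variables. Summing the coefficients of one such term thus gives a single Kronecker product. Moving each cut back to $x$, we find
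$$\operatorname{rank}_xK\le q(8p+1)\,d^{2q}\big((2M^2+1)d^2\big)^{8p+1}.$$
Since $M=8pq$, this is the claimed bound. ∎

We now choose $p$ and $q$ to balance the two terms in the rank.

**Theorem 3.2.** *For every cut $x$ and every $L\ge2$, there is a Hermitian matrix $K$ with $\|K-P\|\le e^{-L}$ and*
$$\operatorname{rank}_xK\le r(L):=\Big\lfloor\exp\Big(C\Delta^{-1/3}\big(L\log(L/\Delta)\big)^{2/3}\Big)\Big\rfloor.$$

*Proof.* Put $\Lambda=\log(L/\Delta)$. In Proposition 3.1, take $q=\lceil\Delta^{-1/3}(L\Lambda)^{2/3}\rceil$ and $p=\lceil C'L/\sqrt{q\Delta}\rceil$, with $C'$ large enough to make the error at most $e^{-L}$. Then $p\le C'q/\Lambda+1$, $\log(2pq)\le C\Lambda$, and $\Lambda\le Cq$. The rank is therefore at most $e^{Cq}$. Replacing $K$ by $(K+K^*)/2$ at most doubles it and does not increase the error. ∎

### 3.2. From the projector to the ground state

From now on, $E_0$ is simple.

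**Corollary 3.3.** *There is a constant $C_0$ such that, for $L\ge L_0:=C_0\Delta^{-1}\log^2(2/\Delta)$ and every cut $x$,*
$$r(L)\le e^L,\qquad\mathcal E_x(r(L))\le2e^{-L/2}.$$

*Proof.* The first inequality holds when $L\Delta\ge C\log^2(L/\Delta)$, which is true for $L\ge L_0$ if $C_0$ is large.

Take $K$ from Theorem 3.2, and let $\psi$ be a unit eigenvector for its largest eigenvalue $\lambda\ge1/2$. Let $s$ be the largest singular value of $\psi$ at the cut, and choose a unit rank-one vector $u$ with $\psi^*u=s$. Since $\operatorname{rank}_xKu\le r(L)$,
$$\lambda s=\psi^*Ku\le s\sqrt{r(L)}\,\|Ku\|.$$
Thus $\|Ku\|\ge\frac12e^{-L/2}$, while $\|(I-\Omega\Omega^*)Ku\|\le e^{-L}$. The sine of the angle between $Ku$ and $\Omega$ is at most $2e^{-L/2}$. A multiple of $Ku$ is the required approximation. ∎

## 4. Approximation accuracy in hybrid compression

Corollary 3.3 gives the exponent $2/3$ with an extra logarithmic factor. An algebraic step removes this factor. We enlarge $C_0$ so that $L_0\ge5$ and put $r_0=r(L_0)$. What we need from the analytical step is
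$$\mathcal E_y(r_0)\le\tfrac14\quad\text{for all cuts }y,\qquad\log r_0\le C\Delta^{-1}\log^2(2/\Delta). \tag{4.1}$$

Fix $x$ and $q$ with $x+q\le n$, and put $k=2^q$. For $1\le s\le q$, let $X_s=\{1,\dots,x+s-1\}$ and $V_s=h_{x+s-1}$. A *weight* on $X_s$ is a Hermitian matrix $W_s$ on these sites with
$$W_s\ge I/k,\qquad\operatorname{tr}(W_s-I/k)=1.$$
For $a\ge0$, define
$$\phi=W_q^{-a}\cdots W_1^{-a}\Omega,\qquad F(a)=\min_{W_1,\dots,W_q}\log\|\phi\|. \tag{4.2}$$
The minimum exists by compactness, and $F(0)=0$.

**Lemma 4.1.** *For $a_0=\sqrt{\Delta/q}/(8d)$, we have $F(a_0)\le a_0q\big(\log r_0+\frac14\log k\big)$.*

*Proof.* Fix $0<a\le a_0$ and minimizing weights. Let $\psi=\phi/\|\phi\|$. Let $\varrho_s$ be its reduced density matrix on $X_s$, so that $\psi^*O\psi=\operatorname{tr}(\varrho_sO)$ for $O$ acting on $X_s$.

*Optimality conditions.* We show by downward induction that $W_s$ commutes with $\varrho_s$. Whenever this holds for an index $t$,
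$$\psi^*W_t^{-a}OW_t^a\psi=\psi^*O\psi\quad\text{for all }O\text{ acting on }X_t. \tag{4.3}$$
Assume it holds for all $t>s$. Change $W_s^{-a}$ to $(I+\epsilon O)W_s^{-a}+o(\epsilon)$, with $O$ acting on $X_s$. Applying (4.3) for $t=q,q-1,\dots,s+1$ gives
$$\frac{d}{d\epsilon}\Big|_{\epsilon=0}\log\|\phi\|=\operatorname{Re}\,\psi^*W_q^{-a}\cdots W_{s+1}^{-a}\,O\,W_{s+1}^a\cdots W_q^a\psi=\operatorname{Re}\operatorname{tr}(\varrho_sO). \tag{4.4}$$
For Hermitian $Y$, the admissible variation $e^{\mathbf i\epsilon Y}W_se^{-\mathbf i\epsilon Y}$ corresponds to $O=\mathbf iY-\mathbf iW_s^{-a}YW_s^a$. The derivative vanishes for every $Y$, so $W_s^a\varrho_sW_s^{-a}$ is Hermitian. Hence $\varrho_s$ commutes with $W_s^{2a}$, and so with $W_s$. This completes the induction.

Let $p_i$ and $w_i$ be the eigenvalues of $\varrho_s$ and $W_s$ in a common orthonormal eigenbasis $e_i$. By (4.4), $w$ satisfies the first-order conditions for minimizing the convex function
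$$\Phi_s(w)=-\sum_ip_i\log w_i\quad\text{subject to}\quad w_i\ge1/k,\quad\sum_i(w_i-1/k)=1.$$
It is therefore a minimizer, and $w_i=\max\{p_i/\lambda,1/k\}$ for some $\lambda>0$. In particular,
$$|\log(w_i/w_j)|\le|\log(p_i/p_j)|\quad\text{if }p_i,p_j>0. \tag{4.5}$$

*The energy of $\psi$.* Put $\mathcal W=W_q^{-a}\cdots W_1^{-a}$. Then $\psi^*\mathcal WH\mathcal W^{-1}\psi=E_0$. The terms $h_y$ with $y\ge x+q$ commute with $\mathcal W$. For $y<x$, conjugation does not change the expectation of $h_y$, by (4.3). The term $V_s$ commutes with $W_t$ for $t<s$, and (4.3) removes the conjugations with $t>s$. Thus
$$\psi^*H\psi-E_0=\sum_{s=1}^q\operatorname{Re}\,\psi^*(V_s-W_s^{-a}V_sW_s^a)\psi. \tag{4.6}$$

For fixed $s$, write $\psi=\sum_{p_i>0}\sqrt{p_i}\,e_i\otimes f_i$ with orthonormal $f_i$. The numbers $v_{ij}=(e_i\otimes f_i)^*V_s(e_j\otimes f_j)$ form a Hermitian matrix. Expanding $V_s$ into $d^2$ Kronecker products and using the Cauchy–Schwarz inequality gives $\sum_j|v_{ij}|\le d^2$.

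For $a\le1/2$, we have $\cosh(au)-1\le4a^2\cosh(u/2)$. With (4.5), the $s$th term of (4.6) is therefore at most
$$\sum_{i,j}\sqrt{p_ip_j}\Big(\cosh\big(a\log\tfrac{w_i}{w_j}\big)-1\Big)|v_{ij}|\le4a^2\sum_{i,j}\frac{p_i+p_j}2|v_{ij}|\le4a^2d^2.$$
So $\psi^*H\psi-E_0\le\Delta/16$, and the gap gives $\|(I-\Omega\Omega^*)\psi\|\le1/4$.

*Integration in $a$.* By (4.1), at each cut $\psi$ is within $1/2$ of a vector of rank at most $r_0$. Hence the $p_i$ other than the $r_0$ largest sum to at most $1/4$. Compare $w$ with the feasible point that spreads the unit excess over $1/k$ equally among those $r_0$ indices, or among all indices if there are fewer. This gives
$$\Phi_s(w)\le\log r_0+\tfrac14\log k.$$

With the minimizing weights held fixed, (4.4) gives $\partial_a\log\|\phi\|=\sum_s\Phi_s(w)$. The function $F$ is a minimum of uniformly Lipschitz functions on $[0,a_0]$, so it is Lipschitz. Wherever it is differentiable, $F'(a)\le q(\log r_0+\frac14\log k)$. Integration proves the lemma. ∎

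**Theorem 4.2.** *If $\log r\ge C\Delta^{-1}\log^2(2/\Delta)$, then at every cut*
$$\mathcal E_x(r)\le\exp\big(-c\sqrt\Delta\,\log^{3/2}r\big). \tag{4.7}$$
*Consequently, for $0<\tau\le1/2$,*
$$\log\chi(n,\tau,\Delta)\le C\Delta^{-1}\log^2(2/\Delta)+C\Delta^{-1/3}\log^{2/3}(n/\tau). \tag{4.8}$$

*Proof.* Let $q=\lfloor\log r/\log(4d)\rfloor$. By (4.1), the hypothesis ensures that $k=2^q\ge(2r_0)^4$. If $x+q>n$, then $\operatorname{rank}_x\Omega\le d^q\le r$ and the error is zero.

Otherwise, take the minimizer in (4.2) for $a=a_0$. Write $W_s^a=M_s+N_s$, where $M_s$ is the part on which the eigenvalues of $W_s$ exceed $2/k$. As a matrix on $X_s$, $M_s$ has rank at most $k$, and $\|N_s\|\le(2/k)^a$. Then
$$\Omega=W_1^a\cdots W_q^a\phi=\sum_{s=1}^qN_1\cdots N_{s-1}M_sW_{s+1}^a\cdots W_q^a\phi+N_1\cdots N_q\phi.$$
The matrix $N_1\cdots N_{s-1}M_s$ acts on $X_s$ and has rank at most $k$. So the $s$th summand has rank at most $k$ at the cut $x+s-1$. The sum over $s$ thus has rank at most $qd^qk\le r$ at the cut $x$. By Lemma 4.1,
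$$\|N_1\cdots N_q\phi\|\le\big(2r_0k^{-3/4}\big)^{a_0q}\le k^{-a_0q/2}=\exp\Big(-\frac{\log2}{16d}\sqrt\Delta\,q^{3/2}\Big).$$
This proves (4.7).

By [14, Theorem 2.2], there is a vector of tensor-train rank at most $r$ within distance $(\sum_x\mathcal E_x(r)^2)^{1/2}$ of $\Omega$. Choosing $r$ so that the right-hand side of (4.7) is at most $\tau/n$ gives (4.8). ∎

## 5. Optimality of the rank bounds

We construct a chain in which a region of any length can open around the central cut at an energy cost of order $\Delta$. Colored particles diffuse inside this region. Keeping it open for imaginary time $t$ costs a factor $e^{-C\Delta t}$, and moving $N$ particles across the cut in that time costs about $e^{-CN^3/t}$. The best choice of $t$ gives $e^{-C\sqrt\Delta N^{3/2}}$. We now make this precise.

### 5.1. A gapped chain

Let $d\ge8$ and $\Delta\le1/10$. The chain has $2m$ sites, with $m\ge3$, and is cut into two halves. Each half is read outward from the cut. Eight basis states of a site are named:

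- a *blank* $\circ$ and a *wall* $\#$;
- six *active* symbols $(u,v)$ with $u\in\{0,1,2\}$ and $v\in\{1,2\}$.

An active site with $u=0$ holds a *hole*; otherwise it holds a *particle* of color $u$. We call $v$ its *label*. A *configuration* is a product basis vector. We define three matrices indexed by configurations.

1. $U$ is diagonal. It counts those of the two central sites that are not walls, plus the bonds inside either half whose (inner, outer) pair is not one of
$$(\text{active},\text{active}),\quad(\text{active},\#),\quad(\#,\circ),\quad(\circ,\circ).$$
2. $\mathcal A$ is the adjacency matrix of the *wall moves* $(\#,\circ)\leftrightarrow(f,\#)$ on (inner, outer) pairs. In the left half, $f=(0,1)$. In the right half, $f$ is $(1,1)$ or $(2,2)$.
3. $\mathcal L$ is the graph Laplacian of the *exchange moves*. These swap a particle and a hole on any two adjacent active sites, and leave the labels in place.

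Set
$$H=\tfrac14\mathcal L+2\Delta\big(U-\tfrac1{18}\mathcal A\big). \tag{5.1}$$
Each bond term has norm at most $\frac12+\frac15(2+\frac{\sqrt2}{18})<1$, so $H$ has the form (1.1). The only configuration with $U=0$ is $\xi_0={\circ}\cdots{\circ}\,\#\#\,{\circ}\cdots{\circ}$.

For $0\le a<m$ and a word $w\in\{1,2\}^b$ with $0\le b<m$, let $\mathcal S(a,w)$ be the set of configurations with the following properties.

- The left half has $a$ active sites with label $1$, then a wall, then blanks.
- The right half has $b$ active sites with labels $w_1,\dots,w_b$, then a wall, then blanks.
- There are exactly $b$ particles, and their colors from left to right are $w_1,\dots,w_b$.

We call the configurations in these sets *admissible*.

**Lemma 5.1.** *The matrix (5.1) has a simple smallest eigenvalue $E_0\in[-2\Delta/3,0]$ and gap at least $\Delta$. Its ground state can be chosen entrywise nonnegative. It vanishes on all inadmissible configurations and satisfies*
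$$\sum_{\xi\in\mathcal S(a,w)}\Omega(\xi)\ge\tfrac12\,45^{-(a+b)}. \tag{5.2}$$

*Proof.* Between consecutive walls in one half there is a forbidden pair, so a configuration has at most $U+2$ walls. Each wall admits at most three moves. An adjacency matrix is bounded above by its degree matrix, so $\mathcal A\le3(U+2)$. Since $\mathcal L\ge0$,
$$H\ge2\Delta\big(\tfrac56U-\tfrac13\big).$$
By the min–max principle, $E_0\ge-2\Delta/3$ and the second eigenvalue is at least $\Delta$. Also $E_0\le\xi_0^*H\xi_0=0$. This proves simplicity and the gap.

The off-diagonal entries of $H$ are nonpositive, so we may take $\Omega\ge0$. The last display and $E_0\le0$ give $\Omega^*U\Omega\le2/5$, and hence $\Omega(\xi_0)\ge1/2$.

Exchange moves preserve the order of the colors, and so preserve each set $\mathcal S(a,w)$. A left wall move adds or removes a hole. A right wall move adds or removes the last particle together with its matching label. Thus the admissible configurations span an invariant subspace. The simple eigenvector $\Omega$ is not orthogonal to this subspace, so it lies in it.

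On admissible configurations $U\le2$, so $2\Delta U-E_0\le5\Delta$. The eigenvalue equation therefore gives the entrywise inequality
$$\big(\tfrac14\mathcal L+5\Delta\big)\Omega\ge\tfrac\Delta9\,\mathcal A\Omega\ge0. \tag{5.3}$$
Sum (5.3) over $\mathcal S=\mathcal S(a,w)$; the Laplacian term sums to zero. Let $\mathcal S'$ be obtained by decreasing $a$ by one or deleting the last letter of $w$. Every element of $\mathcal S'$ has a wall move into $\mathcal S$. Hence $\sum_{\mathcal S}\Omega\ge\frac1{45}\sum_{\mathcal S'}\Omega$, and (5.2) follows by induction. ∎

### 5.2. Lower bounds for the singular values

If $a=b=N$, an element of $\mathcal S(N,w)$ is determined by the positions of $N$ particles among $2N$ sites. On this set, $e^{-t\mathcal L}$ is the transition matrix of the symmetric exclusion process, in which each particle jumps to each vacant neighboring site at rate one. The cost $N^3/t$ of a large current is known for this process on the infinite line [4]. We prove the finite version that we need.

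**Lemma 5.2.** *Let $2/N\le\beta\le1$ and $t=2N/\beta$. From any initial state, the probability that at least $N/2$ particles are in the left half at time $t$ is at least $\frac12e^{-\beta N^2-3N}$.*

*Proof.* Consider first the biased process, in which left jumps have rate $e^\beta$ and right jumps have rate $e^{-\beta}$. Let $g(y)$ be the number of particles minus the number of holes among the first $y$ sites, and put $Z(y)=e^{-\beta g(y)}$.

For $0<y<2N$, the generator maps $Z(y)$ to $-2\sinh\beta\,Z(y)$ at a local minimum of $g$, to $2\sinh\beta\,Z(y)$ at a local maximum, and to zero otherwise. In all three cases, this equals $Z(y-1)+Z(y+1)-2\cosh\beta\,Z(y)$. So the expectation $z(y,s)$ of $Z(y)$ at time $s$ solves
$$\partial_sz(y,s)=z(y-1,s)+z(y+1,s)-2\cosh\beta\,z(y,s),$$
with $z(0,s)=z(2N,s)=1$ and $z(y,0)\le e^{\beta N}$. The function
$$\frac{\cosh(\beta(y-N))}{\cosh(\beta N)}+e^{\beta N-(2\cosh\beta-2)s}$$
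solves the same equation and dominates these data. By the maximum principle and $2\cosh\beta-2\ge\beta^2$, we get $z(N,t)\le3e^{-\beta N}<1/2$. Markov's inequality shows that $g(N)>0$ at time $t$ with probability at least $1/2$.

We now remove the bias. Along a path, let $D$ be the number of left jumps minus the number of right jumps. Let $\ell$ and $\ell'$ be the numbers of left and right jumps available at a given time. The density of the biased path law with respect to the symmetric one is
$$\exp\Big(\beta D-\int_0^t\big[(\cosh\beta-1)(\ell+\ell')+\sinh\beta\,(\ell-\ell')\big]\,ds\Big).$$
Each particle has net displacement at most $N$, so $D\le N^2$. Local minima and maxima of $g$ alternate, so $|\ell-\ell'|\le1$. The density is therefore at most $e^{\beta N^2+t\sinh\beta}\le e^{\beta N^2+3N}$, which proves the lemma. ∎

**Theorem 5.3.** *At the central cut, the ground state of (5.1) satisfies, for every integer $k\ge1$ with $2k<m$,*
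$$\sigma_{2^k}\ge\theta_k:=\exp\big(-Ck-C\sqrt\Delta\,k^{3/2}\big).$$

*Proof.* Put $N=2k$, $\beta=\max\{2/N,\sqrt{\Delta/N}\}$, and $t=2N/\beta$. Fix $w\in\{1,2\}^N$, and let $\omega$ be the restriction of $\Omega$ to $\mathcal S(N,w)$.

By (5.3), $(\mathcal L+20\Delta)\omega\ge0$ entrywise. Since $e^{-s\mathcal L}$ has nonnegative entries, $e^{-s(\mathcal L+20\Delta)}\omega$ is entrywise nonincreasing in $s$. Thus
$$\omega\ge e^{-20\Delta t}e^{-t\mathcal L}\omega.$$
Sum this over the configurations with at least $k$ particles in the left half. There are at most $4^N$ of them. By Lemma 5.2 and (5.2), one of them, say $\xi_w$, satisfies
$$\Omega(\xi_w)\ge4^{-N-1}\,45^{-2N}\exp\big(-40\Delta N/\beta-\beta N^2-3N\big)\ge\theta_k.$$

Now take $2^k$ words $w$ with distinct prefixes $(w_1,\dots,w_k)$. In the matrix of $\Omega$ at the central cut, select the rows given by the left halves of the $\xi_w$ and the columns given by their right halves. The left half of $\xi_w$ records the prefix in its first $k$ colors, and the right half records it in its first $k$ labels.

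For $w\ne w'$, joining the left half of $\xi_w$ to the right half of $\xi_{w'}$ therefore gives an inadmissible configuration. The selected $2^k\times2^k$ submatrix is diagonal, with diagonal entries at least $\theta_k$. Passing to a submatrix cannot increase singular values, so $\sigma_{2^k}\ge\theta_k$. ∎

*Remark.* The exponents in Theorem 3.2 are also optimal. If $K$ has Kronecker rank less than $2^k$ at the central cut, then $K\xi_0$ has rank less than $2^k$. Hence $\|K-P\|\ge\|K\xi_0-\Omega(\xi_0)\Omega\|\ge\theta_k/2$.

### 5.3. The optimal tensor-train rank

**Theorem 5.4.** *Let $d\ge8$, $\Delta\le1/10$, $0<\tau\le1/2$, and $L=\log(n/\tau)$. Then*
$$\log\big(2\chi(n,\tau,\Delta)\big)\ge c\min\{n,\ L,\ \Delta^{-1/3}L^{2/3}\}. \tag{5.4}$$
*If $L\ge\Delta^{-1}\log^3(2/\Delta)$, then (1.3) holds.*

*Proof.* Let $k=\lfloor c_1\min\{n,L,\Delta^{-1/3}L^{2/3}\}\rfloor$ for a small constant $c_1\le1/6$. It suffices to show that $\chi\ge2^k$, and we may assume $k\ge1$.

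Place $J=\lfloor n/(4k+2)\rfloor\ge n/(12k)$ uncoupled copies of (5.1), each with $m=2k+1$, side by side. Fix the remaining sites in the blank state by one-site terms with gap one. The resulting matrix has the form (1.1) and gap at least $\Delta$. Its ground state is $\Psi=\Omega^{\otimes J}\otimes{\circ}\cdots{\circ}$.

Let $v$ have tensor-train rank less than $2^k$. Contract its first copy with $\Omega$ to obtain $v'=(\Omega^*\otimes I)v$, which also has tensor-train rank less than $2^k$. For any unit vector $u$, the singular values of $\Omega\otimes u$ at the center of the first copy are those of $\Omega$. Theorem 5.3 thus gives
$$\|v'\|^2=\max_{\|u\|=1}|(\Omega\otimes u)^*v|^2\le(1-\theta_k^2)\|v\|^2.$$
Repeating this for all copies gives $|\Psi^*v|^2\le(1-\theta_k^2)^J\|v\|^2$. Consequently,
$$\|\Psi-v\|^2\ge1-(1-\theta_k^2)^J\ge\tfrac12\min\{1,J\theta_k^2\}.$$

If $c_1$ is small enough, then $24k\theta_k^{-2}<e^L\le n/\tau^2$, and so $J\theta_k^2>2\tau^2$. Hence $\|\Psi-v\|>\tau$, which proves (5.4).

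Finally, suppose $L\ge\Delta^{-1}\log^3(2/\Delta)$. Then
$$\Delta^{-1}\log^2(2/\Delta)\le\Delta^{-1/3}L^{2/3}\le L.$$
Combining (5.4) with (4.8) and the trivial bound $\chi\le d^n$ gives (1.3). ∎

## 6. Conclusions

We have determined the worst-case tensor-train rank of gapped ground states, up to constants in its logarithm, in the range stated in (1.3). The exponent of $\log(n/\tau)$ is $2/3$, and that of $1/\Delta$ is $1/3$. Proxy points give these exponents because they separate the resolvent of two half-chains at a cost independent of their sizes and norms.

Some questions remain. For projectors onto degenerate ground spaces, our upper and lower bounds on the logarithm of the rank differ by a logarithmic factor. The extremal chain has local dimension eight and a distinguished central bond, so it does not decide the rate for smaller local dimensions or for translation-invariant chains. Our results concern the existence of approximations, and we do not claim a running time for computing them.
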